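\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Cx}{{\mathbf C}^{\times}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Ebar}{\overline{\mathcal E}}
\newcommand{\Vbar}{\overline{\mathcal V}}
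\newcommand{\Bbar}{\overline{B}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\MW}{\operatorname{MW}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ot}{\otimes}

\begin{document}

\title{Deautonomization of Algebraically Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Integrable systems tend to come in threes. The Calogero-Moser and
Ruijsenaars particle systems, the classical spin chains and the discrete
Painlev\'e equations all have rational, trigonometric and elliptic versions,
attached to the groups $\C$, $\Cx$ and an elliptic curve $E$. Moreover, the
familiar phase spaces have ``twisted'' deformations, in which the Liouville
tori disappear and the translations along them become non-autonomous
difference equations. The prototype of such a twist is the passage from
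$T^*E$ to the surface $E^\natural$, which carries the Calogero-Moser spectral
sheaves of Ben-Zvi and Nevins \cite{BN}. For one degree of freedom, both
phenomena are explained by Sakai's theory of rational surfaces \cite{Sakai}.

We show that both are general theorems, valid for any number of degrees of
freedom and with no reference to a Lax pair or a spectral curve. We start
from a projective Poisson variety containing a Lagrangian abelian variety,
and impose an irreducibility condition on the monodromy. Our first theorem
says that such a system is either a compact symplectic variety, or is of
{\em additive}, {\em multiplicative} or {\em elliptic} type. In the last
three cases it determines a one-dimensional group $\G$ in which its masses
take values. Our second theorem says that, for a fibration of one of these
three types with klt singularities, a finite index subgroup of the
translations along the tori deforms to {\em discrete Painlev\'e systems}.
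These are birational Poisson maps which shift the masses by multiples of a
step in $\G$, and whose degrees grow at most quadratically.

The paper is organized as follows. Section \ref{review} fixes the setting and
gives examples, Section \ref{types} establishes the division into types,
Section \ref{twistor} constructs the twisted phase spaces and follows them
through flops, and Section \ref{deaut} contains the construction of the
difference equations.

\subsection{Review of Integrable Systems}
In Section \ref{review} we define a {\em complete integrable system} to be a
normal projective Poisson variety $(Y,\sigma)$, together with a Lagrangian
abelian variety $A$ in the open set $X$ where $Y$ is smooth and $\sigma$ is
inverse to a symplectic form $\omega$. Hitchin and Calogero-Moser systems
have compactifications of this kind, usually singular ones. The system is
{\em irreducible} if the monodromy of the Liouville tori fixes no nonzero
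class in $H^1(A,\Q)$ and only the multiples of the polarization in
$H^2(A,\Q)$. The condition serves to exclude products and free centers of
mass.

\subsection{The Four Types}
Section \ref{types} studies the periods of $\omega$. Let
$\Gamma\subset H_2(X,\Z)$ be the group of cycles having intersection number
zero with every algebraic divisor on $X$, and put
$$\Pi=\Big\{\int_\gamma\omega\;:\;\gamma\in\Gamma\Big\},\qquad \G=\C/\Pi .$$
For an arbitrary projective Poisson variety $\Pi$ need not be discrete, as a
generic toric bracket shows. A Liouville torus changes this.

\begin{thm}[Theorem \ref{four types}]\label{intro types}
For an irreducible complete integrable system, every logarithmic $2$-form on
$X$ is a constant multiple of $\omega$. Either $\omega$ extends
holomorphically to a resolution of $Y$ (the {\em K3 type}), or $\Pi$ is
discrete and $\G$ is $\C$, $\Cx$ or an elliptic curve.
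\end{thm}

In the latter case the period of $\omega$ over a cycle $\gamma$, taken modulo
$\Pi$, depends only on the intersection numbers of $\gamma$ with divisors. We
call it the {\em mass} $m_\gamma\in\G$. For surfaces this is the period map
of Looijenga and Sakai \cite{Looijenga,Sakai}. The theorem implies that every
additive system has a Seiberg-Witten differential, and that a log-canonical
bracket can underlie an irreducible complete system only if its coefficients
are proportional to integers (Corollaries \ref{SW} and \ref{cluster}).

The proof compares a logarithmic form with $\omega$ through a recursion
operator. The cubic condition of Donagi and Markman \cite{DM} shows that this
operator is killed by the derivative of the period map. The main point,
Lemma \ref{regularity}, is that the Poisson structure on $Y$ bounds its growth
along every divisor, however badly the tori degenerate there. It is then
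flat, by the argument of Griffiths and Schmid for the theorem of the fixed
part.

\subsection{Twistor Families and Flops}
The tweaking flows of \cite{BN} come from a cohomology class which deforms
every sheaf at once, and so defines a vector field on moduli. In Section
\ref{twistor} we apply the same principle to Poisson varieties, which we
reglue by the hamiltonian flows of the logarithms of the transition functions
of a line bundle. The result is a family $(Y_t,\sigma_t)$, indexed by small
$t\in\Pic(Y)\ot\C$, with
$$[\omega_t]=[\omega]+c_1(t).$$
These deformations are not new. They are Kaledin's twistor deformations
\cite{Kaledin,Nam1}, and on compact Poisson manifolds they were constructed by
Goto and Hitchin \cite{Goto,Hitchin}. What we need is that they are compatible
with flops (Proposition \ref{flops}). For symplectic varieties over an affine
base this is the subject of \cite{Kaledin,Nam1,Nam2}. Here the flopping locus
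may lie where $\sigma$ degenerates.

\subsection{Deautonomization}
In Section \ref{deaut} we assume that the tori are the general fibers of a
morphism $f:Y\to W$. The translations of the generic fiber form the
Mordell-Weil group $\MW$, whose elements are the B\"acklund transformations of
the system. By irreducibility, the restriction of $c_1(t)$ to $A$ is given by
a single linear function $\hbar(t)$, the {\em step}.

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $f:Y\to W$ be an irreducible complete integrable system of additive,
multiplicative or elliptic type, with klt singularities. Replace $Y$ by a
relatively minimal model. Then every $\phi$ in a finite index subgroup of
$\MW$ extends, for small $t$, to a family of birational Poisson maps
$$\phi_t:Y_t\dashrightarrow Y_{\phi_*t}$$
which are isomorphisms in codimension one. They preserve $\hbar$, and for
every cycle $\gamma$ orthogonal to the vertical divisors they act by
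$$m_\gamma\longmapsto m_\gamma+\nu_\gamma(\phi)\,\hbar\qquad\text{in }\G.$$
The integers $\nu_\gamma(\phi)$ all vanish only if $\phi$ has finite order.
For $t$ small enough depending on $n$, the degree of the $n$th iterate is
given by a fixed polynomial in $n$ of degree at most two.
\end{thm}

Thus the type of the system decides whether one obtains a difference, a
$q$-difference or an elliptic difference equation. Being an isomorphism in
codimension one is the geometric form of singularity confinement.

\subsection{Motivation}
The deautonomization of integrable maps of the plane is well understood in
terms of rational elliptic surfaces \cite{Sakai,CDT}. In higher dimension, the
constructions known to us rest on additional structure or on explicit
formulas. They use moduli of difference equations and of sheaves on
noncommutative surfaces \cite{AB,Rains}, cluster algebras \cite{BGM}, or a
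direct analysis of singularities \cite{STC,WGR}. Theorem \ref{intro main}
replaces this input by a Poisson compactification.

Similarly, Harder \cite{Harder} singled out the log symplectic forms of
{\em pure weight} $0$, $1$ or $2$, and studied the consequences of that
hypothesis. Theorem \ref{intro types} shows that purity is forced by
integrability. It may also be read as a logarithmic converse to the fact that
$H^2$ of an irreducible hyperk\"ahler manifold restricts with rank one to a
Lagrangian fiber. (In that compact setting, $2$-forms are analyzed through the
fibration in \cite{Abasheva}.) Finally, Seiberg-Witten theory asks for a
differential whose residues are the masses \cite{DW}, and relates the masses
to the Mordell-Weil group \cite{CC}. Our results derive statements of both
kinds from integrability.

We do not obtain an analog of Sakai's list of root systems, and our families
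are constructed only near the autonomous system.

\section{Review of Integrable Systems}\label{review}

\subsection{Complete Systems}
All varieties are complex. Let $Y$ be a normal projective variety of dimension
$2g>0$ with a Poisson bracket on $\cO_Y$, and let $\sigma$ be the
corresponding bivector on $Y_{reg}$. By normality, a bracket given outside a
subset of codimension two extends to $Y$. We write $X\subset Y_{reg}$ for the
locus where $\sigma$ is nondegenerate, and $\omega$ for the symplectic form on
$X$ with $i_{\sigma(\alpha)}\omega=\alpha$. The hamiltonian derivation of a
function $h$ is $\xi_h=\sigma(dh)$.

\begin{defn}
A {\em complete integrable system} with $g$ degrees of freedom is a triple
$(Y,\sigma,A)$, where $A\subset X$ is a Lagrangian abelian variety.
\end{defn}

We call a prime divisor of $Y$ a {\em boundary divisor} if it is disjoint from
$X$, and an {\em interior divisor} otherwise.

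\begin{lemma}\label{boundary}
At the generic point of a boundary divisor $D$, the bivector $\sigma$ is a
section of $\wedge^2T_Y(-\log D)$.
\end{lemma}
\begin{proof}
Hamiltonian flows preserve $\sigma^g$, hence each component of its zero locus.
So if $y$ is a local equation of $D$, then $\{y,h\}$ is divisible by $y$ for
every $h$.
\end{proof}

A regular form on $X$ is {\em logarithmic} if it has logarithmic poles on one,
and hence on every, normal crossings compactification. Let $\Log^k(X)$ be the
space of logarithmic $k$-forms. By Deligne \cite{Deligne}, such forms are
closed, they pull back to logarithmic forms under any morphism of smooth
varieties, and $\Log^k(X)$ maps isomorphically to $F^kH^k(X,\C)$.

\subsection{The Liouville Tori}
A compact K\"ahler Lagrangian submanifold of a holomorphic symplectic manifold
has unobstructed deformations, all of them Lagrangian \cite{Voisin,BM}. The
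Lagrangian abelian varieties in $X$ are therefore parametrized by a smooth open
subscheme of the Hilbert scheme of $Y$. Let $B$ be its connected component
containing $A$, and $\pi:\cA\to B$ the universal family. The normal bundle of
each torus is isomorphic to its cotangent bundle, hence trivial. So
$\dim B=g$ and the evaluation map $\cA\to X$ is \'etale. We pull back tensors
along this map without changing notation. A polyvector field on $X$ is
{\em vertical} if its pullback lies in $\wedge^\bullet T_{\cA/B}$.

\begin{defn}
Let $\Inv^k\subset H^k(A,\Q)$ be the subspace fixed by $\pi_1(B)$. The system
is {\em irreducible} if $\Inv^1=0$ and $\dim\Inv^2=1$.
\end{defn}

Let $(\cV,\nabla)$ be the Gauss-Manin bundle of $R^1\pi_*\Q$, and
$\cE=\pi_*\Omega^1_{\cA/B}=F^1\cV$ the Hodge bundle. An ample class on $Y$
polarizes $\cV$ and identifies $\cV/\cE$ with $\cE^\vee=\pi_*T_{\cA/B}$. Thus
\begin{equation}\label{graded}
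\Gr^1_F\wedge^2\cV=\End\cE,\qquad \Gr^0_F\wedge^k\cV=\wedge^k\cE^\vee .
\end{equation}
We write $\theta=\Gr_F\nabla$. For a tangent vector $v$ to $B$, the map
$\theta_v:\cE\to\cE^\vee$ is a symmetric bilinear form on $\cE$.

\subsection{Examples}
A rational elliptic surface with a Poisson structure vanishing on a fiber is
an irreducible system with $g=1$. So is a projective elliptic K3 surface. The
Hilbert scheme of $g$ points on either surface is Poisson \cite{Bottacin}, and
products of $g$ distinct general fibers are Liouville tori. The monodromy acts
on each factor separately and permutes the factors, so these systems are
irreducible. They realize all four types in every dimension.

A second source is homogeneity. Let $m:\cX\to\C$ be a family of Poisson
varieties with normal total space, with a $\Cx$-action for which $m$ and the
symplectic form have weight one. Suppose that the hamiltonians have positive
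weights and, together with $m$, define a projective map $\cX\to\C^{g+1}$ whose
general fibers are Liouville tori. Remove the fiber over the origin and divide
by $\Cx$. The quotient $Y$ is a compactification of $m^{-1}(1)$, fibered over a
weighted projective space, and the invariant bracket $m\{\,,\}$ descends to
it. If $\cX$ has quotient singularities then so does $Y$, which is therefore
klt. Parabolic Hitchin systems whose residues have eigenvalues proportional
to $m$ are of this form.

This applies to the elliptic Calogero-Moser system of $n$ particles with the
center of mass removed, in its Hitchin description \cite{DW,BN}. At zero
coupling the monodromy is $S_n$, acting on the tensor product of $H^1(E)$ with
the reflection representation. It has no invariants there, and a single line
of invariants in the exterior square. Loops of tori persist at small coupling,
so the system is irreducible.

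\section{The Four Types}\label{types}

Throughout this section $(Y,\sigma,A)$ is a complete integrable system.

\subsection{Recursion Operators}
Let $\eta$ be a closed regular $2$-form on $X$ which vanishes on the fibers of
$\pi$. Contraction with lifts of tangent vectors gives a map
$\eta_B:T_B\to\cE$, which we also regard as a $\cV$-valued $1$-form. Its periods
are the integrals of $\eta$ along $1$-cycles in the fibers, so they are closed
$1$-forms. In other words,
\begin{equation}\label{closed}
\nabla_v\,\eta_B(v')=\nabla_{v'}\,\eta_B(v)
\quad\text{for commuting vector fields } v,v' .
\end{equation}
The map $\omega_B$ is an isomorphism.

\begin{defn}
The {\em recursion operator} of $\eta$ is
$R_\eta=\eta_B\circ\omega_B^{-1}\in\End\cE$.
\end{defn}

\begin{lemma}\label{killed}
As a section of $\Gr^1_F\wedge^2\cV$, the operator $R_\eta$ is killed by
$\theta$.
\end{lemma}
\begin{proof}
We must show that $\theta_v(R_\eta\alpha,\alpha')$ is symmetric in
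$\alpha,\alpha'\in\cE$. Use \eqref{closed} modulo $\cE$, first for $\eta$, then
for $\omega$, then for $\eta$ again:
$$\theta_v(\eta_Bv',\omega_Bv'')=\theta_{v'}(\eta_Bv,\omega_Bv'')
=\theta_{v''}(\eta_Bv,\omega_Bv')=\theta_v(\eta_Bv'',\omega_Bv').\qedhere$$
\end{proof}

\subsection{Growth Along Divisors}\label{growth}
We aim to show that certain sections are flat. This can be checked on a finite
\'etale cover, so until the end of the proof of Proposition \ref{flat} we
replace $B$ by a connected cover on which $R^1\pi_*(\Z/3)$ is trivial. All
local monodromies are then unipotent.

Let $K=\C(B)$ and $K'=\C(\cA)$, and let $Y'$ be the normalization of $Y$ in
$K'$. By Zariski's main theorem, $\cA$ is an open subset of $Y'$. Fix a prime
divisor $D'\subset Y'\smallsetminus\cA$, with valuation $w$ and local ring
$\cO_w$. Let $D\subset Y$ be its image and $y$ a local equation of $D$.

Since $\pi$ is proper, the restriction of $w$ to $K$ is nontrivial. It is
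therefore divisorial. We realize it by a smooth divisor $\Delta$ in a smooth
variety $\Bbar$, with $\Bbar\smallsetminus\Delta$ open in $B$. We work near the
generic point of $\Delta$, with coordinates $s,b_2,\dots,b_g$ such that
$\Delta=\{s=0\}$. By resolution of singularities, $\pi$ extends to a projective
morphism $P\to\Bbar$ with $P$ smooth, such that the preimage of $\Delta$ has
simple normal crossings, its strata are smooth over $\Delta$, and one of its
components realizes $w$.

Let $\Vbar$ be Deligne's canonical extension of $\cV$, on which $\nabla$ has a
logarithmic pole with nilpotent residue. By Steenbrink \cite{Steenbrink}, the
subbundle of $\Vbar$ extending $\cE$ is
\begin{equation}\label{steenbrink}
\Ebar=\pi_*\Omega^1_{P/\Bbar}(\log).
\end{equation}

\begin{lemma}\label{regularity}
\mbox{}
\begin{enumerate}
\item A vertical $k$-vector field which is regular on $Y_{reg}$ defines a
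section of $\wedge^k\Ebar^\vee$.
\item If $\eta\in\Log^2(X)$ vanishes on the fibers of $\pi$, then $R_\eta$
preserves $\Ebar$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $\cO_w$-lattices
$$\Lambda_0=\cO_w\ot\Omega^1_Y\;\subset\;
\Lambda_1=\cO_w\ot\Omega^1_Y(\log D)$$
in $\Omega^1_{K'}$. Ramification does not change logarithmic forms, so
$\Lambda_1$ is also the stalk of $\Omega^1_P(\log)$ at $w$. The coefficient of
$dy/y$ defines a surjection $\rho:\Lambda_1\to\cO_w/(y)$ with kernel
$\Lambda_0$. Modulo the maximal ideal, $\rho$ is a nonzero multiple of the
residue along $D'$. Hence $\rho(ds/s)$ is a unit and the $\rho(db_i)$ are not.
In particular $\Lambda_1=\Lambda_0+\cO_w\,ds/s$.

By \eqref{steenbrink}, sections of $\Ebar$ lift to $\Lambda_1$. A vertical
polyvector has zero contraction with $ds/s$. We conclude:
\begin{itemize}
\item[$(*)$] a rational vertical $k$-vector field on $\cA$ which takes values
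in $\cO_w$ on $\wedge^k\Lambda_0$ lies in $\cO_w\ot\wedge^k\Ebar^\vee$.
\end{itemize}
This proves (1).

For (2), note that $\sigma$ identifies $K'\ot\Omega^1_K$ with the space
$K'\ot\cE^\vee$ of rational vertical vector fields. The transpose of $R_\eta$
becomes the operator
$$N\alpha=i_{\sigma(\alpha)}\eta$$
on $K'\ot\Omega^1_K$. This space contains three lattices:
$$M_1=\cO_w\ot\Omega^1_{\Bbar}(\log\Delta),\qquad M_0=M_1\cap\Lambda_0,\qquad
M=\sigma^{-1}(\cO_w\ot\Ebar^\vee).$$
The map $P\to\Bbar$ is log smooth, so $M_1=\Lambda_1\cap(K'\ot\Omega^1_K)$. The
map $\rho$ identifies $M_1/M_0$ with $\cO_w/(y)$. We must prove $NM\subset M$.

The form $\eta$ is logarithmic on $P$ and vanishes on fibers. By
\eqref{steenbrink}, $\eta_B$ is a section of
$\Omega^1_{\Bbar}(\log\Delta)\ot\Ebar$, which means that
\begin{equation}\label{NM}
NM\subset M_1 .
\end{equation}
So we are done whenever $M_1\subset M$. If $D$ is a boundary divisor, this
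inclusion follows from Lemma \ref{boundary} and $(*)$.

Suppose then that $D$ is interior. Both $\sigma$ and $\eta$ are regular at its
generic point, so $N$ preserves $M_0$, and $M_0\subset M$ by $(*)$. There are
two cases.

Assume first that $M\subset M_1$. Every submodule of $\cO_w/(y)$ is the kernel
of multiplication by some $a\in\cO_w$, so
$$M=\{\alpha\in M_1\;:\;a\alpha\in M_0\}$$
for some $a$. If $\alpha\in M$, then $N\alpha\in M_1$ by \eqref{NM}, and
$aN\alpha=N(a\alpha)\in M_0$. Thus $N\alpha\in M$.

Assume finally that $M\not\subset M_1$. Write
$$\omega_B=\frac{ds}{s}\ot\alpha_1+\sum_{i\geq2}db_i\ot\alpha_i ,$$
with $\alpha_i$ rational sections of $\Ebar$. The lattice $M$ is spanned by the
pairings of $\omega_B$ with sections of $\Ebar^\vee$, so the largest order $k$
of a pole of the $\alpha_i$ along $\Delta$ is positive. By \eqref{closed},
$$\nabla_{s\partial/\partial s}\,\alpha_i=\nabla_{\partial/\partial b_i}\,\alpha_1
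\qquad(i\geq 2).$$
The operator on the left preserves the order of a pole, since it acts on
$s^{-j}\Vbar/s^{-j+1}\Vbar$ as $-j$ plus a nilpotent. The operator on the right
does not increase it. Hence $\alpha_1$ has a pole of order exactly $k$. Choose
a section $u$ of $\Ebar^\vee$ with $\langle s^k\alpha_1,u\rangle=1$. Then $M$
contains
$$s^k\langle\omega_B,u\rangle=\frac{ds}{s}+\sum_{i\geq2}c_i\,db_i,
\qquad c_i\in\cO_w .$$
The image of this element under $\rho$ is a unit. Since $M$ also contains
$M_0$, it contains $M_1$, and \eqref{NM} finishes the proof.
\end{proof}

\subsection{Flatness}
We now use the method of \cite[\S7]{Schmid}. The graded pieces in
\eqref{graded} are regarded as $C^\infty$ subbundles of $\wedge^k\cV$ by the
Hodge decomposition.

\begin{prop}\label{flat}
The sections of $\wedge^k\cE^\vee$ and of $\End\cE$ considered in Lemma
\ref{regularity} are flat.
\end{prop}
\begin{proof}
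Let $\beta\neq0$ be such a section. It is holomorphic, and $\theta\beta=0$,
trivially in the first case and by Lemma \ref{killed} in the second. Write
$\nabla=\partial+\overline\partial+\theta+\theta^*$, where
$\partial+\overline\partial$ is the Chern connection of the Hodge metric. Along
any disc in $B$ with coordinate $z$, Griffiths' curvature formula gives
\begin{equation}\label{curvature}
\frac{\partial^2|\beta|^2}{\partial z\,\partial\bar z}
=|\partial_z\beta|^2+|\theta^*_{\bar z}\beta|^2 .
\end{equation}
By the Cauchy-Schwarz inequality, $\log|\beta|$ is plurisubharmonic. We pull it
back to $\cA\subset Y'$.

Sections of the canonical extension have Hodge norm bounded by a power of
$-\log|s|$ \cite{Schmid}. By Lemma \ref{regularity}, it follows that
$\log|\beta|\leq C\log(-\log|s|)$ near a general point of each divisor
$D'\subset Y'\smallsetminus\cA$. For every $\epsilon>0$ the function
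$\log|\beta|+\epsilon\log|s|$ therefore tends to $-\infty$ along $D'$. The
maximum principle on transverse discs shows that $\log|\beta|$ is locally
bounded above, so it extends plurisubharmonically across the general point of
$D'$. Plurisubharmonic functions on a normal space extend across analytic
subsets of codimension two \cite{GR}. So $\log|\beta|$ extends to the compact
space $Y'$, and is constant. Now \eqref{curvature} gives
$\partial\beta=\theta^*\beta=0$, whence $\nabla\beta=0$.
\end{proof}

We return to the original base $B$.

\begin{thm}\label{bound}
For any complete integrable system,
$$\dim\big(\Log^2(X)+\C\omega\big)\leq\dim\Inv^2,\qquad
\dim\Log^1(X)\leq\dim\Inv^1.$$
If the system is irreducible, $Y_{reg}$ carries no nonzero vertical bivector
field.
\end{thm}
\begin{proof}
Let $\eta\in\Log^2(X)+\C\omega$. Its restriction to the fibers of $\pi$ is an
invariant class of type $(2,0)$. If this class vanishes, then $R_\eta$ is
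defined. Since $R_\omega$ is the identity, which corresponds to the
polarization, Proposition \ref{flat} shows that $R_\eta$ is an invariant class
of type $(1,1)$. If this class also vanishes, then $\eta$ is a section of
$\pi^*\Omega^2_B$, so the bivector $(\wedge^2\sigma)(\eta)$ is vertical. It is
regular along the boundary divisors, by Lemma \ref{boundary} and because
$(\wedge^2\sigma)(\omega)=\pm\sigma$. By Proposition \ref{flat} it is an
invariant class of type $(0,2)$, which vanishes only if $\eta=0$. This proves
the first inequality. The second is proved in the same way, using the
restriction of a $1$-form $\alpha$ to the fibers and then the vector field
$\sigma(\alpha)$. The last assertion holds because an irreducible system has no
invariant class of type $(0,2)$.
\end{proof}

\subsection{The Classification}
Recall the groups $\Gamma$, $\Pi$ and $\G=\C/\Pi$ from the introduction. We say
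that $\omega$ {\em has poles} if it does not extend holomorphically to a
resolution of $Y$.

\begin{thm}\label{four types}
Let $(Y,\sigma,A)$ be an irreducible complete integrable system. Then
$\Log^2(X)\subset\C\omega$, and exactly one of the following holds.
\begin{enumerate}
\item {\bf Additive:} $\omega$ is not logarithmic. Then $H^2(X,\Q)$ is spanned
by divisor classes, and $\G=\C$.
\item {\bf Multiplicative:} $\omega$ is logarithmic and has poles, $\Gamma$ has
rank one, and $\G\simeq\Cx$.
\item {\bf Elliptic:} $\omega$ is logarithmic and has poles, $\Gamma$ has rank
two, and $\G$ is an elliptic curve.
\item {\bf K3:} $\omega$ has no poles. Then $X=Y_{reg}$, and $H^2(X,\Q)$ is pure
with $h^{2,0}=1$.
\end{enumerate}
\end{thm}
\begin{proof}
The first assertion is Theorem \ref{bound}. The Hodge numbers $h^{p,q}$ of the
mixed Hodge structure $H=H^2(X,\Q)$ vanish unless $p,q\leq 2\leq p+q$, and
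$$h^{2,0}+h^{2,1}+h^{2,2}=\dim\Log^2(X)\leq1 .$$
Here $h^{2,0}$ is the number of independent holomorphic $2$-forms on a
resolution of $Y$. If $h^{2,0}=1$, then $H$ is pure and $\omega$ is such a form.
As $\omega^g$ has a pole along any boundary divisor, there are none, and we are
in case (4).

Suppose $h^{2,0}=0$. By the Lefschetz theorem, $W_2H$ is the span of the divisor
classes, so $\Gamma\ot\Q$ is dual to $H/W_2H$. If $\omega$ is not logarithmic,
this quotient is zero. Otherwise the image of $[\omega]$ spans $F^2(H/W_2H)$. If
$h^{2,2}=1$, the quotient has dimension one, and $\Pi$ is infinite cyclic. If
$h^{2,1}=1$, the images of $[\omega]$ and of its conjugate form a basis of the
quotient. Integration is then an isomorphism $\Gamma\ot{\mathbf R}\to\C$, and
$\Pi$ is a lattice.
\end{proof}

\begin{corollary}\label{vanishing}
If the system is irreducible and not of K3 type, and $Y$ has rational
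singularities, then $H^1(Y,\cO)=H^2(Y,\cO)=0$.
\end{corollary}
\begin{proof}
By Theorems \ref{bound} and \ref{four types}, a resolution of $Y$ has no
holomorphic $1$-forms or $2$-forms.
\end{proof}

\begin{corollary}[Seiberg-Witten Differentials]\label{SW}
For an additive system there are divisors $D_j\subset X$ and constants $c_j$
with the following property. On every affine open subset of $X$ we have
$\omega=d\lambda$, where $\lambda$ is a rational $1$-form whose only
singularities are logarithmic poles of residue $c_j$ along the $D_j$.
\end{corollary}
\begin{proof}
The class $[\omega]$ is a linear combination of classes of prime divisors
$D_j$. On an affine open set each $\cO(D_j)$ has an algebraic connection. Its
connection form $\lambda_j$, taken with respect to the canonical section, has
residue one along $D_j$, and $d\lambda_j$ is a regular form representing
$-2\pi i[D_j]$. For suitable $c_j$ the form $\omega-\sum c_jd\lambda_j$ has
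class zero, so it is exact by the algebraic de Rham theorem.
\end{proof}

\begin{corollary}[Integrality]\label{cluster}
Suppose an irreducible complete system has birational coordinates in which
$\omega=\sum_{i<j}\lambda_{ij}\,d\log x_i\wedge d\log x_j$, with
$\lambda_{ij}\in\C$. Then it is multiplicative, and $(\lambda_{ij})$ is
proportional to an integer matrix.
\end{corollary}
\begin{proof}
Let $U$ be an open set common to $X$ and $(\Cx)^{2g}$. The space
$H^2((\Cx)^{2g})$ injects into $\Gr^W_4H^2(U)$, so the image of $[\omega]$ there
is nonzero. It comes from $\Gr^W_4H^2(X)$, which therefore has dimension one.
So the image is a multiple of a rational class.
\end{proof}

\section{Twistor Families and Flops}\label{twistor}

In this section we use the analytic topology. A {\em Poisson deformation} over
$S$ is a flat deformation with an $\cO_S$-linear Poisson bracket extending the
given one.

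\subsection{Twistor Families}
Let $U$ be a Poisson complex space with line bundles $L_1,\dots,L_r$. Let $S$ be
the germ of $\C^r$ at the origin, or its formal completion, with coordinates
$t_k$ and maximal ideal $\fm$. We write $t=\sum t_kL_k$. The following is a
version of Kaledin's notion \cite{Kaledin} with several parameters.

\begin{defn}\label{twistor def}
A {\em twistor family} for $(U,L_1,\dots,L_r)$ is a Poisson deformation
$\cU\to S$, with line bundles $\cL_k$ extending the $L_k$, together with a
derivation $E_z$ of $\cO_\cU$ for each system $z=(z_1,\dots,z_r)$ of local frames
of the $\cL_k$. These must be compatible with restriction and satisfy:
\begin{enumerate}
\item $E_z$ preserves the bracket, $E_z(t_k)=t_k$, and
$E_z(\cO_\cU)\subset\fm\cO_\cU$;
\item for invertible functions $u_1,\dots,u_r$,
$$E_{uz}=E_z+\frac{1}{2\pi i}\sum_k t_k\,\xi_{\log u_k}.$$
\end{enumerate}
\end{defn}

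\begin{lemma}\label{unique}
If $H^1(U,\cO)=0$, any two twistor families for $(U,L_1,\dots,L_r)$ are formally
isomorphic as Poisson deformations.
\end{lemma}
\begin{proof}
The derivation $E_z$ acts on $\fm^n\cO_\cU/\fm^{n+1}\cO_\cU$ by the scalar $n$.
So on the formal completion its kernel is a Poisson subalgebra mapping
isomorphically to $\cO_U$, and it identifies the completion with $\cO_U[[t]]$.
Given local frames $z,z'$ for the two families, there is therefore a local
isomorphism $\psi_{z,z'}$ of Poisson deformations which intertwines $E_z$ and
$E'_{z'}$. This property determines it modulo each power of $\fm$.

Suppose that the two families, with their line bundles and derivations, have
been identified modulo $\fm^n$. For $n=1$ there is nothing to do. Consider
pairs of frames $z,z'$ which correspond modulo $\fm^n$. Then $\psi_{z,z'}$
extends the given identification. If $uz,u'z'$ is another such pair, then
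$\psi_{z,z'}$ takes $u$ to $u'$ modulo $\fm^n$. Because of the factors $t_k$ in
condition (2), it intertwines $E_{uz}$ and $E'_{u'z'}$ modulo $\fm^{n+1}$. Hence
the $\psi_{z,z'}$ glue to an isomorphism modulo $\fm^{n+1}$. The obstruction to
lifting the identification of each line bundle lies in
$H^1(U,\cO)\ot\fm^n/\fm^{n+1}=0$, so the induction continues.
\end{proof}

\begin{remark}\label{artin}
Two projective Poisson deformations over the germ $S$ which are formally
isomorphic are isomorphic. Indeed, their isomorphisms are parametrized by a
locally closed subspace of a relative Hilbert space. By Artin's approximation
theorem \cite{Artin}, a formal section of this space through the identity can
be replaced by a convergent one.
\end{remark}

\subsection{Tweaking Poisson Varieties}
For smooth $Y$ and one parameter, the deformation in the next proposition and
the formula for its periods are in \cite{Hitchin}. We give a proof which
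allows singularities.

\begin{prop}\label{exist}
Let $Y$ be a normal projective Poisson variety with
$H^1(Y,\cO)=H^2(Y,\cO)=0$. For any line bundles $L_1,\dots,L_r$ there is a
projective twistor family $\cY\to S$ over a neighborhood of $0\in\C^r$. Its
fibers $Y_t$ are normal. Their symplectic loci $X_t$ are diffeomorphic to $X$,
by transport along rays, and
\begin{equation}\label{periods}
[\omega_t]=[\omega]+\sum_k t_k\,c_1(L_k)\quad\text{in } H^2(X,\C).
\end{equation}
\end{prop}
\begin{proof}
Embed $Y$ in a projective space so that $H^1(Y,\cO(1))=0$. Subschemes equipped
with a Poisson bracket are parametrized by a scheme which is affine over the
Hilbert scheme. Let $T$ be its analytic germ at $Y$, possibly nonreduced, and
$\cY_T\to T$ the universal family. By cohomology and base change,
$H^2(\cY_T,\cO)$ and $H^1(\cY_T,\cO(1))$ vanish. By the exponential sequence,
each $L_k$ extends to a line bundle $\cL_k$ on $\cY_T$.

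Fix $k$ and let $u_{ij}$ be transition functions for $\cL_k$. Over
$T[\epsilon]$, with $\epsilon^2=0$, reglue the trivial extension of $\cY_T$ by
the Poisson automorphisms
$$1+\frac{\epsilon}{2\pi i}\,\xi_{\log u_{ij}} .$$
The two vanishing statements show that $\cO(1)$ and its sections extend to the
reglued family. It is therefore pulled back by a map $T[\epsilon]\to T$
extending the identity, that is, by a vector field $v_k$ on $T$. Explicitly,
after adjusting the sign, each local frame $z_k$ of $\cL_k$ determines a lift
$v_{k,z_k}$ of $v_k$ to $\cY_T$ which preserves the bracket, and
$$v_{k,uz_k}=v_{k,z_k}+\frac{1}{2\pi i}\,\xi_{\log u}.$$

Holomorphic vector fields on complex spaces have local flows \cite{Kaup}. Let
$c(t)\in T$ be the image of the base point under the time one flow of
$\sum t_kv_k$. The map $c:S\to T$ takes the Euler vector field to
$\sum t_kv_k$. Hence the derivations
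$$E_z=\sum_k t_k\Big(v_{k,z_k}+\frac{\partial}{\partial t_k}\Big)$$
of $\cY_T\times S$ restrict to $\cY=\cY_T\times_TS$, and make it a twistor
family. Normality of the fibers is an open condition.

Now restrict to a line $\lambda\mapsto\lambda t$, on which $E_z$ is divisible by
$\lambda$. Choose hermitian metrics on the $\cL_k$. By condition (2) of
Definition \ref{twistor def}, the expression
$$v=\lambda^{-1}E_z-\frac{1}{2\pi i}\sum_k t_k\,
\sigma\big(\partial\log|z_k|^2\big)$$
is independent of $z$, and defines a $C^\infty$ lift of
$\partial/\partial\lambda$. Locally it is a combination, with $C^\infty$
coefficients, of holomorphic derivations preserving the bracket. So the flow of
$v+\bar v$ exists on the proper family and preserves the symplectic loci of the
fibers. Since $\lambda^{-1}E_z$ preserves the relative symplectic form, the
derivative of that form along the flow is
$$-\frac{1}{2\pi i}\sum_k t_k\,d\,\partial\log|z_k|^2 .$$
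This is the Chern form of $\sum t_k\cL_k$, which proves \eqref{periods}.
\end{proof}

\begin{remark}\label{basis}
Let $L'_j=\bigotimes_k L_k^{n_{jk}}$, where $(n_{jk})$ is a square matrix with
nonzero determinant. A twistor family for the $L_k$ is then one for the $L'_j$,
with $\sum t_kL_k=\sum t'_jL'_j$. Indeed, frames of the $\cL'_j$ locally
determine frames of the $\cL_k$ up to roots of unity, which do not affect
$E_z$. Any two bases of $\Pic(Y)\ot\Q$ have a common replacement of this kind.
By Lemma \ref{unique} and Remark \ref{artin}, we obtain a germ of a family over
$\Pic(Y)\ot\C$ whose isomorphism class is independent of all choices. We call it
{\em the twistor family of $Y$}.
\end{remark}

\subsection{Flops}
A {\em pseudo-isomorphism} is a birational map which is an isomorphism in
codimension one. By a pseudo-isomorphism of families we mean a bimeromorphic
map over the base which is an isomorphism outside analytic subsets having
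codimension at least two in every fiber.

\begin{prop}\label{flops}
Let $Y\xrightarrow{\,c\,}Z\xleftarrow{\,c^+}Y^+$ be small birational Poisson
morphisms of normal projective varieties with rational singularities, and
suppose $H^1(Y,\cO)=H^2(Y,\cO)=0$. Let $L_k$ and $L_k^+$ be line bundles on $Y$
and $Y^+$ which correspond under strict transform. Then $Y\dashrightarrow Y^+$
extends to a Poisson pseudo-isomorphism $\cY\dashrightarrow\cY^+$ of their
twistor families.
\end{prop}
\begin{proof}
The structure sheaves of the three varieties have the same cohomology, so both
families exist.

We first deform the contractions. Choose an ample line bundle $H$ on $Z$ with
$H^1(Z,H^n)=0$ for all $n\geq0$. As the singularities are rational,
$H^1(Y,c^*H^n)=0$ as well. The bundle $c^*H$ extends to $\cY$. The section ring
of the extension is flat over $\cO_{S,0}$ and reduces to the section ring of
$(Z,H)$. Its Proj is a projective deformation $\cZ$ of $Z$, with a morphism
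$\cY\to\cZ$ extending $c$. By flatness, this morphism is an isomorphism near any
point where $c$ is. By semicontinuity of fiber dimension, it is a
pseudo-isomorphism of families. The space $\cZ$ is normal, so it inherits the
bracket. We define $\cY^+\to\cZ^+$ in the same way.

Let $\Sigma\subset Z$ be the locus over which $c$ or $c^+$ is not an isomorphism,
and let $j:U\to Z$ be its complement. The exceptional loci have codimension at
least two and positive-dimensional fibers, so $\Sigma$ has codimension at least
{\em three}. Rational singularities are Cohen-Macaulay. On a Cohen-Macaulay
space, removing an analytic subset of codimension at least three does not change
$H^1(\cO)$ \cite{Scheja}. Therefore
$$H^1(U,\cO)=H^1(Z,\cO)=0 .$$
The formal completions of $\cY$ and $\cY^+$ restrict to twistor families of $U$
for the same line bundles. By Lemma \ref{unique}, these restrictions are
isomorphic.

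Since $Z$ is normal, the structure sheaf of any infinitesimal flat deformation
of $Z$ is the direct image under $j$ of its restriction to $U$. So $\cZ$ and
$\cZ^+$ are formally isomorphic Poisson deformations. By Remark \ref{artin} they
are isomorphic, and the diagram $\cY\to\cZ\simeq\cZ^+\leftarrow\cY^+$ gives the
required map.
\end{proof}

\section{Deautonomization}\label{deaut}

In this section $(Y,\sigma,A)$ is an irreducible complete integrable system
which is not of K3 type. We assume that $Y$ has klt singularities, and that $A$
is a general fiber of a surjective morphism $f:Y\to W$ to a normal projective
variety. A divisor is {\em vertical} if it does not dominate $W$. We use the
terminology of \cite{KM}, and recall that klt singularities are rational.

\subsection{Minimal Models}
A klt variety, projective over a base, whose very general fiber has a good
minimal model has a good minimal model over that base
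\cite[Theorem 2.12]{HX}. We apply this to $f$. The map to the minimal model
extracts no divisors, so the bracket extends to it. The map is an isomorphism
over a dense open subset of $W$, since $A$ contains no rational curves. So the
new system is again irreducible and not of K3 type. We replace $Y$ by this model
and $W$ by the relative canonical model, which is birational to $W$. From now on
$Y$ is {\em relatively minimal}: it is $\Q$-factorial and klt, and
$$K_Y\sim_\Q f^*(\text{a $\Q$-Cartier divisor on }W).$$

The generic fiber of $f$ is a torsor under an abelian variety over $\C(W)$. The
rational points of this abelian variety form the Mordell-Weil group $\MW$, which
acts on $Y$ by birational maps over $W$.

\begin{lemma}\label{MW}
There is a subgroup $\MW_0\subset\MW$ of finite index whose elements are Poisson
pseudo-automorphisms of $Y$ fixing every vertical prime divisor.
\end{lemma}
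\begin{proof}
The divisor of $\omega^g$ on $Y$ is vertical and $\Q$-linearly equivalent to a
pullback. A rational function with vertical divisor comes from $W$, so this
divisor equals $f^*D_W$ for a $\Q$-Cartier divisor $D_W$. The discrepancy of a
divisorial valuation $w$ over $Y$ is therefore
$$a(w)=\operatorname{ord}_w(\omega^g)-w(f^*D_W).$$
Translations preserve the top form $\omega^g$ and act trivially on $W$, so they
preserve $a$.

Let $W^\circ\subset W$ be a smooth dense open set over which $f$ is smooth with
abelian fibers. Rational sections of an abelian scheme over a smooth base are
regular, so $\MW$ acts by automorphisms over $W^\circ$. It fixes each vertical
prime divisor there, since such a divisor is the full preimage of its image.
Consider the valuations with $a(w)\leq0$ whose centers lie over
$W\smallsetminus W^\circ$. There are finitely many, because $Y$ is klt
\cite[Proposition 2.36]{KM}. They include all prime divisors of $Y$ over
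$W\smallsetminus W^\circ$, and $\MW$ permutes them. Let $\MW_0$ be the kernel of
this action. Its elements are pseudo-automorphisms fixing all vertical prime
divisors.

For $\phi\in\MW_0$, the bivector $\phi_*\sigma-\sigma$ is regular on $Y_{reg}$.
The hamiltonian vector fields of functions from $W$ are invariant under
translations, so this bivector is vertical. It vanishes by Theorem \ref{bound}.
\end{proof}

The next lemma is standard; compare \cite{Kawamata}.

\begin{lemma}\label{factor}
Every $\phi\in\MW_0$ is a composite
$$Y=Y^0\to Z^1\leftarrow Y^1\to\cdots\to Z^n\leftarrow Y^n=Y$$
of small birational morphisms and their inverses. All these varieties are
projective and Poisson with rational singularities, and the $Y^i$ are
$\Q$-factorial.
\end{lemma}
\begin{proof}
Let $H'$ be the strict transform under $\phi^{-1}$ of a general very ample
divisor. It is big and movable, and $(Y,\epsilon H')$ is klt for small
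$\epsilon>0$. For a klt pair with big boundary, the minimal model program with
scaling over $W$ terminates \cite{BCHM}. Here $K_Y+\epsilon H'$ is numerically
equivalent over $W$ to $\epsilon H'$. So no divisor is contracted, and every step
is a flip. The base of a flipping contraction of a klt pair has rational
singularities. On the last model $Y^n$ the transform of $H'$ is semiample over
$W$, and defines the map to $Y$ induced by $\phi$. This is a small morphism onto
a $\Q$-factorial variety, hence an isomorphism. The bracket extends to each model
by normality.
\end{proof}

\subsection{Discrete Painlev\'e Systems}
By Corollary \ref{vanishing}, $Y$ has a twistor family $(Y_t,\sigma_t)$, defined
for $t$ near $0$ in $\Pic(Y)\ot\C$. By \eqref{periods}, the periods of
$\omega_t$ over $\Gamma$ do not depend on $t$. We may therefore regard all the
masses
$$m_\gamma(t)=\int_\gamma\omega_t=\int_\gamma\omega+t\cdot\gamma,
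\qquad\gamma\in H_2(X,\Z),$$
as elements of the one group $\G$.

By irreducibility, the image of $\Pic(Y)$ in $H^2(A,\Z)$ is infinite cyclic.
Choose a line bundle $\Theta$ on $Y$ mapping to its ample generator, and define
the {\em step} $\hbar(t)$ by
$$c_1(t)|_A=\hbar(t)\,c_1(\Theta)|_A .$$
When $\hbar(t)\neq0$ there is no small deformation of the torus $A$ in $Y_t$,
because the restriction of $[\omega_t]$ to it would be both of type $(2,0)$ and
a nonzero multiple of a real class.

\begin{thm}\label{main}
Let $f:Y\to W$ be a relatively minimal irreducible system of additive,
multiplicative or elliptic type, and let $\phi\in\MW_0$.
\begin{enumerate}
\item The map $\phi$ extends to a holomorphic family of Poisson
pseudo-isomorphisms $\phi_t:Y_t\dashrightarrow Y_{\phi_*t}$, for $t$ in a
neighborhood of $0\in\Pic(Y)\ot\C$.
\item We have $\hbar(\phi_*t)=\hbar(t)$. If $\gamma\in H_2(X,\Z)$ is orthogonal
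to all vertical divisors, then
$$m_\gamma(\phi_*t)=m_\gamma(t)+\nu_\gamma(\phi)\,\hbar(t).$$
The $\nu_\gamma:\MW_0\to\Z$ are homomorphisms, and their common kernel is the
torsion subgroup.
\item There is a polynomial $d$ of degree at most two such that, for each
$n\geq1$ and all sufficiently small $t$, the iterate
$\phi_{\phi_*^{n-1}t}\circ\cdots\circ\phi_{\phi_*t}\circ\phi_t$ has degree $d(n)$.
\end{enumerate}
\end{thm}

Here the degree of a map $\psi$ is $\psi^*H\cdot H^{2g-1}$, with $H$ the
hyperplane class of the family.

\begin{proof}
Factor $\phi$ as in Lemma \ref{factor}. Choose a basis $L_1,\dots,L_r$ of
$\Pic(Y)\ot\Q$ whose strict transforms on all the $Y^i$ are line bundles.
Proposition \ref{flops} gives Poisson pseudo-isomorphisms between the twistor
families of consecutive models. On the last model, which is $(Y,\sigma)$ by Lemma
\ref{MW}, the line bundles are the $\phi_*L_k$. By Remark \ref{basis}, its
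twistor family is the pullback of that of $Y$ under $t\mapsto\phi_*t$. This
proves (1).

Next, let $V\subset\Pic(Y)\ot\Q$ be the span of the vertical divisors.
Translations act trivially on the cohomology of a fiber, so $\phi_*-1$ takes
values in $\ker\hbar$. They also fix each algebraically trivial line bundle on
the generic fiber, so $\phi_*-1$ maps $\ker\hbar$ into $V$. Finally it kills $V$,
by Lemma \ref{MW}. Thus
\begin{equation}\label{unipotent}
\Pic(Y)\ot\Q\xrightarrow{\;\phi_*-1\;}\ker\hbar
\xrightarrow{\;\phi_*-1\;}V\xrightarrow{\;\phi_*-1\;}0 .
\end{equation}
Applying this to $t-\hbar(t)\Theta$, we find
$$\phi_*t-t\equiv\hbar(t)\,(\phi_*\Theta-\Theta)\pmod{V\ot\C}.$$
This gives the formula in (2), with
$\nu_\gamma(\phi)=(\phi_*\Theta-\Theta)\cdot\gamma$. It is an integer because $X$
is smooth, and the formula shows that it is additive in $\phi$.

Suppose that all the $\nu_\gamma(\phi)$ vanish. Then the class of
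$\phi_*\Theta-\Theta$ in $H^2(X,\Q)$ is a combination of vertical divisors. Take
a resolution $\widetilde Y\to Y$ which is an isomorphism over $X$. The kernel of
$H^2(\widetilde Y,\Q)\to H^2(X,\Q)$ is spanned by the divisors in
$\widetilde Y\smallsetminus X$, and these are vertical. Since
$H^1(\widetilde Y,\cO)=0$, a multiple of $\phi_*\Theta-\Theta$ is linearly
equivalent to a vertical divisor, and so is trivial on the generic fiber. As
$\Theta$ is ample there, $\phi$ has finite order. This proves (2).

By \eqref{unipotent}, $(\phi_*-1)^3=0$. So the degree $d(n)$ of $\phi^n$ is a
polynomial in $n$ of degree at most two. For fixed $n$, the iterates in (3) form
a pseudo-isomorphism of families over a neighborhood of $0$. Consider the strict
transform of a general hyperplane section under its inverse. The locus where the
map is not an isomorphism contains no divisor of any fiber. So this strict
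transform cuts each $Y_t$ in the pullback of a hyperplane section by the
corresponding iterate. These divisors form a continuous family of cycles, and
all have the degree $d(n)$ of the central one.
\end{proof}

\begin{remark}
The isomorphism constructed in Lemma \ref{unique} is unique when
$H^0(U,\cO)=\C$, since the identifications of the line bundles can then be
changed only by units from the base. So if one omits the use of Artin's theorem,
the maps $\phi_t$ are canonical, and define an action of the whole group $\MW_0$
on the formal twistor family by pseudo-automorphisms.
\end{remark}

\begin{remark}
Let $Y$ be a rational elliptic surface whose fibers are irreducible, except
possibly the one on which $\sigma$ vanishes. Then every vertical divisor has
class zero in $H^2(X,\Q)$, and (2) applies to all the masses. When that fiber is
smooth there are eight independent masses at $\hbar=0$, the group $\G$ is the
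fiber itself, and $\phi_t$ is Sakai's elliptic Painlev\'e equation. A fiber of
type $I_n$ gives the $q$-Painlev\'e equations, and the remaining Kodaira types
give the additive ones.
\end{remark}

\end{document}
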